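# Varieties of General Type with Good Reduction at Every Prime

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $X$ be a smooth projective scheme over $\mathbf Z$. Such schemes are subject to strong restrictions. Answering a question of Shafarevich, Abrashkin and Fontaine proved that $X$ cannot be a curve of positive genus, and more generally that $h^{p,q}(X_{\mathbf C})=0$ when $p\ne q$ and $p+q\le3$ [Ab, F1, F2]. Schröer showed that $X$ cannot be an Enriques surface [Sc], and other surfaces are studied in [BMP]. Chenevier has shown, assuming the Hasse–Weil conjectures, that $X$ cannot be a hypersurface of degree at least three in $\mathbf P^N$ with $2\le N\le554$ [Ch]. The familiar examples, such as flag varieties, toric varieties and $\overline M_{0,n}$, are geometrically rational. These results leave open Shafarevich's question in higher dimensions: can $X_{\mathbf Q}$ be of general type and of positive dimension?

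We shall show that it can. For every $n\ge4$ we construct a smooth projective scheme over $\mathbf Z$ whose generic fibre is birational to the moduli space $M_{2,n}$ of $n$-pointed curves of genus two (Theorem 9). This gives varieties of general type over $\mathbf Q$ with good reduction at every prime, in every dimension at least 18 (Corollary 10). We know of no earlier example. Siegel cusp forms of degree two and level one give holomorphic forms on these schemes (Corollary 11).

The stack $\overline{\mathcal M}_{2,n}$ is smooth and proper over $\mathbf Z$, but its coarse space is singular. Bergh [Be] showed how to pass from a smooth stack with finite diagonalisable stabilisers to a smooth coarse space, over any base. This does not apply to $\overline{\mathcal M}_{2,n}$, which has wild stabilisers in small characteristics. So we need a compactification without wild stabilisers.

Smyth [Sm] obtained new compactifications in genus one by trading subcurves with few special points for Gorenstein singularities, and Battistella [Ba] did so in genus two. Both work over $\mathbf Z[1/6]$. We use their idea, and we allow non-reduced curves, which also appear in [BC]. Our compactification is a quotient in the sense of geometric invariant theory. It is therefore projective by construction, and only necessary conditions for semistability are needed. Four one-parameter subgroups exclude all wild stabilisers, and all singularities except those caused by points colliding at a cusp. These are resolved by blowing up.

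Section 1 recalls Knudsen's stabilisation and extends it to Gorenstein curves. Section 2 constructs the quotient and examines its stabilisers. Section 3 resolves its singularities and proves the main result, Theorem 9. Section 4 gives the consequences for Kodaira dimension and Hodge numbers.

## 1. Stabilisation

A *family of curves* will mean a flat projective morphism of noetherian schemes whose fibres are Gorenstein of pure dimension one. The fibres need not be reduced. The letter $k$ denotes an algebraically closed field.

Let $C\to S$ be a family of curves, and let $\Sigma$ be a sum of disjoint sections in its smooth locus. Let $q$ be any further section, with ideal $I$. Relative duality gives an exact sequence
$$0\to\mathcal O_C\to I^\vee\to q_*q^*\omega_{C/S}^{-1}\to0. \tag{1}$$
It commutes with base change, because $\mathcal Ext^i(\mathcal O_q,\mathcal O_C)$ vanishes on every fibre for $i\neq1$ [AK, §1]. Following Knudsen [Kn, §2], embed $\mathcal O_C$ diagonally and define the *stabilisation*
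$$c:\ C'=\operatorname{Proj}\operatorname{Sym}\big((I^\vee\oplus\mathcal O_C(\Sigma))/\mathcal O_C\big)\longrightarrow C.$$
This construction is local on $C$ and commutes with base change, and $c$ is an isomorphism away from $q$.

Knudsen describes $C'$ over the open set where the fibres are at worst nodal. There $C'$ is flat and nodal, $\Sigma$ and $q$ lift to disjoint sections $\Sigma'$ and $q'$ in the smooth locus, and $\omega_{C'/S}(\Sigma')=c^*(\omega_{C/S}(\Sigma))$. Call $\tau$ the *parameter* of a node with local equation $uv=\tau$. There are three cases.

* If $q$ passes through a smooth point outside $\Sigma$, nothing changes.
* If $q$ meets $\Sigma$ along $\tau=0$, a line is attached at a node with parameter $\tau$.
* If $q$ is the section $(u,v)=(\tau',\tau'')$ through a node, this node is replaced by a line with two nodes, whose parameters are $\tau'$ and $\tau''$.

At other singular points the construction is a Kustin–Miller unprojection [PR]. We prove what we need.

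**LEMMA 1.** *The morphism $C'\to S$ is a family of curves, and $q$ lifts to a section $q'$ in its smooth locus. Suppose that $q$ lies in an affine open subset $\operatorname{Spec}R$ of $C\setminus\Sigma$ over $\operatorname{Spec}A$, and that $\varphi\in\operatorname{Hom}(I,R)$ generates $I^\vee/R$. Then*
$$c^{-1}(\operatorname{Spec}R)\setminus q'=\operatorname{Spec}R[s]/(as-\varphi(a):a\in I). \tag{2}$$
*If $A=k$ and $q$ is singular, then $c^{-1}(q)$ is a projective line with coordinate $s$. The singular points of $C'$ on this line are the eigenvalues of $\varphi$ on $I/I^2$.*

**PROOF:** By Knudsen's results we may work away from $\Sigma$. By (1), the module $I^\vee$ is generated by $1$ and $\varphi$, with relations $a\cdot\varphi=\varphi(a)\cdot1$ for $a\in I$. So $\operatorname{Sym}I^\vee$ is the cokernel of
$$I[s,t]\to R[s,t],\qquad g\mapsto sg-t\varphi(g).$$
This map preserves the coefficient of the highest power of $s$. It is therefore injective. Since $R=A\oplus I$, the degree $d$ part of its cokernel is the $A$-module
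$$Rt^d\oplus Ast^{d-1}\oplus\dots\oplus As^d.$$
Thus $C'$ is flat, and $t=0$ is a relative Cartier divisor isomorphic to $\operatorname{Spec}A$. This divisor is $q'$, the family is smooth along it, and (2) holds.

Now let $A=k$, and write the ring in (2) as $R[s]/J$. The ideal $J\cong I[s]$ is a maximal Cohen–Macaulay module over the two-dimensional Gorenstein ring $R[s]$. Hence $R[s]/J$ is Cohen–Macaulay of pure dimension one. Its canonical module is
$$\operatorname{Hom}(J,R[s])/R[s]=I^\vee[s]/(s-\varphi).$$
This is generated by $1$, so $R[s]/J$ is Gorenstein.

Finally let $q$ be singular, and localise at $q$. Then $\varphi(I)\subset I$, since otherwise $I$ would have a free summand and so be principal. Thus $c^{-1}(q)$ is the whole line. The cotangent space of $C'$ at the point $s=\sigma$ of this line is $k\oplus\operatorname{coker}(\sigma-\varphi\mid I/I^2)$, which gives the last assertion. $\Box$

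For a plane curve $F=z_1A_1+z_2A_2=0$ with $I=(z_1,z_2)$ we may take
$$\varphi(z_1)=A_2,\qquad\varphi(z_2)=-A_1. \tag{3}$$
By (1) it suffices to check that, in the local ring of a fibre at $q$, this $\varphi$ is not multiplication by an element $r$. If it were, we would have $A_2=rz_1+gF$ and $A_1=-rz_2+g'F$. Then $F=(z_1g'+z_2g)F$, which is impossible.

Now let $V$ be an affine space over $\mathbf Z$. Let $C_0\to V$ be a family of curves which is at worst nodal outside codimension two in $V$, and whose generic fibre is smooth and geometrically connected. We define its *tower* $C_j\to Y_j$. Put $Y_0=V$ and $Y_j=C_{j-1}$, and let $C_j$ be the stabilisation of $C_{j-1}\times_{Y_{j-1}}Y_j$ along the diagonal.

Each $Y_j$ is flat, projective and Gorenstein over $V$, and has integral generic fibre. It is therefore integral, and it is birational to the $j$th fibre power of $C_0$. Any group acting on $C_0\to V$ acts on the tower.

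Let $\Sigma_j$ be the sum of the $j$ sections of $C_j$, and let $\Delta_j$ be the last of them. Let $\rho_j:C_j\to C_{j-1}$ be $c$ followed by the first projection. Then there is a canonical isomorphism
$$\omega_{C_j/Y_j}(\Sigma_j)\cong\rho_j^*\big(\omega_{C_{j-1}/Y_{j-1}}(\Sigma_{j-1})\big)\otimes\mathcal O(\Delta_j). \tag{4}$$
Indeed this holds over the locus of nodal curves in $V$. By flatness the remaining locus has codimension at least two in $C_j$, and $C_j$ is Cohen–Macaulay, so the isomorphism extends. Along $\Delta_j$ the left side of (4) is canonically trivialised by the residue.

Let $z\in Y_n(k)$ have images $z_j\in Y_j(k)$. Then $z_j$ is a point of the fibre of $C_{j-1}$ over $z_{j-1}$. The maps $\rho$ carry it to a point of $C_i$ for each $i<j$, and finally to a point $c_j$ of the fibre of $C_0$ over $z_0$. We call the index $j$

* *free* if, for each $i$ with $1\le i<j$, its image in $C_i$ does not lie on $\Delta_i$;
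* *deep* if $z_j$ is a singular point of its fibre which is not a node.

Being free is an open condition on $z$, and being deep is a closed condition. A deep index is free, since stabilisation produces only nodes over a smooth point. The first index over a given point $c$ is free, and it is deep if $c$ is singular and not a node. If $c$ is smooth, no other index over $c$ is free.

## 2. Semistability

Let $V\cong\mathbf A^{11}_{\mathbf Z}$ be the space of equations
$$F=y^2+h(\xi_0,\xi_1)\,y-f(\xi_0,\xi_1),$$
where $h$ and $f$ are binary forms of degrees 3 and 6. Let $C_0\to V$ be the family of double covers $C_F$ of $\mathbf P^1$ which they define. In the chart $\xi_0=1$ we write $x=\xi_1$, $h=\sum h_ix^i$ and $f=\sum f_ix^i$.

Let $G=GL_2\ltimes U$ be the group of substitutions
$$g:(\xi,y)\mapsto(A\xi,\ \det(A)\,y+\beta(\xi)),$$
where $\beta\in U\cong\mathbf G_a^4$ is a binary cubic. It acts on $V$ by $gF=\det(A)^2F\circ g^{-1}$, and it acts on $C_0$. The form $(\xi_0d\xi_1-\xi_1d\xi_0)/F_y$ gives an equivariant isomorphism $\omega_{C_0/V}\cong\mathcal O(1)$. Every smooth curve of genus two is some $C_F$, and every isomorphism between two such curves comes from a unique element of $G$.

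Any singular point of $C_F$ over $k$ can be moved by $G(k)$ to $x=y=0$, so that $h_0=f_0=f_1=0$. If it is not a node, the quadratic part of $F$ is a square, and we can also arrange that $h_1=f_2=0$. These are five conditions depending on three parameters, so the curves are at worst nodal outside codimension two. If now $f_3\ne0$, the point is a *cusp*, with complete local ring $k[[t^2,t^3]]$. If $f_3=0$ we call it a *higher singularity*. A non-reduced $C_F$ is $G(k)$-equivalent to $y^2=0$, and all its points are higher singularities.

Fix $n\ge4$, and let $Y=Y_n$ be the $n$th stage of the tower. Let $x_j\in\mathbf P^1$ be the image of $c_j$. We use the following equivariant line bundles on $Y$, written additively:

* $\psi_j=x_j^*\mathcal O(1)$;
* $N_j$, the pullback of $\omega_{C_{j-1}/Y_{j-1}}(\Sigma_{j-1})$ from $Y_j=C_{j-1}$;
* $\lambda$, the trivial bundle with character $\det(A)^{-1}$.

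By (4) we have $N_j=\psi_j+D_j$, where $D_j$ is an invariant effective Cartier divisor whose support is the locus where $j$ is not free. Choose rational numbers with
$$\tfrac32<\mu<2,\qquad\epsilon_j>0,\qquad\epsilon:=\sum_j\epsilon_j<2\mu-3, \tag{5}$$
and put
$$L=\sum_{j=1}^n(N_j+\epsilon_j\psi_j)-\mu\lambda.$$
Let $Y^{ss}$ be the set of points at which some invariant section of some positive integral multiple of $L$ does not vanish.

**LEMMA 2.** *The $\mathbf Q$-line bundle $L$ is ample, and $Y^{ss}$ is not empty.*

**PROOF:** By induction on $j$, the bundle (4) has non-negative degree on every complete irreducible curve in a fibre of $C_j\to V$. Indeed the degree is zero if the curve lies in $\Delta_j$, and otherwise both factors on the right have non-negative degree. So $N_j$ is nef over $V$, as is $\psi_j$.

The same formula shows by induction that the bundle (4) is ample over $Y_j$, since a line contracted by $c$ meets $\Delta_j$. Hence some positive combination of the $N_j$ is ample over $V$. Thus $L$ is the sum of a relatively ample class and a relatively nef class. As $V$ is affine, $L$ is ample.

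The determinant $[ij]$ of the homogeneous coordinates of $x_i$ and $x_j$ is an invariant section of $\psi_i+\psi_j-\lambda$. The discriminant of $h^2+4f$ is an invariant section of $10\lambda$. Since $1+\epsilon_j<(n+\epsilon)/2$ for every $j$, some product of the $[ij]$ is a section of a multiple of
$$\sum_j(1+\epsilon_j)\psi_j-\tfrac12(n+\epsilon)\lambda.$$
Since $(n+\epsilon)/2>\mu$, we can multiply a power of this product by powers of the discriminant and of the canonical sections of the $D_j$ to get a non-zero invariant section of a multiple of $L$. $\Box$

Although $G$ is not reductive, the quotient exists. We use Alper's adequate moduli spaces [Al], through three facts.

1. If $GL_2$ acts on a finitely generated $\mathbf Z$-algebra, the ring of invariants is finitely generated, and its spectrum is an adequate moduli space of the quotient stack [Se], [Al, §9].
2. Adequately affine morphisms are closed under composition, and the property descends along faithfully flat base change [Al, §4.2].
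3. For a stack with quasi-finite separated diagonal, an adequate moduli space exists if and only if the inertia is finite, and it is then the coarse space [Al, Theorem 8.3.2].

**LEMMA 3.** *The stack $[Y^{ss}/G]$ has an adequate moduli space which is projective over $\mathbf Z$.*

**PROOF:** Let $S\subset V$ be given by $f_0=f_2=f_4=f_6=0$, and consider the action map
$$U\times S\to V,\qquad(\beta,h,f)\mapsto(h-2\beta,\ f-\beta^2+\beta h).$$
This is a weighted homogeneous map between affine spaces of the same dimension. At a $k$-point over the origin we have $f=-\beta^2$. If $\beta\ne0$, the lowest term of $\beta^2$ has even degree in $x$, contrary to the definition of $S$. So only the origin maps to the origin. The map is therefore finite, and hence flat and surjective.

Let $\operatorname{Spec}B\to V$ be $G$-equivariant and of finite type. By what we have just shown, $[\operatorname{Spec}B/U]$ is the quotient of the affine scheme $\operatorname{Spec}B\times_VS$ by a finite flat groupoid. Its coarse space is thus $\operatorname{Spec}B^U$, and $B^U$ is finitely generated. The three facts above now show that $B^G=(B^U)^{GL_2}$ is finitely generated, and that its spectrum is an adequate moduli space of $[\operatorname{Spec}B/G]$.

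Apply this to the section ring of an integral multiple of $L$, and to the affine open sets on which its invariant elements do not vanish. The required space is $\operatorname{Proj}$ of the invariant section ring. $\Box$

**PROPOSITION 4.** *Let $z\in Y^{ss}(k)$ lie over $F$.*

(a) *At least four indices are free.*

(b) *If $C_F$ is not reduced, at most three indices are deep.*

(c) *If $C_F$ is singular over $x\in\mathbf P^1$, at least two free indices $j$ have $x_j\ne x$.*

(d) *At most one deep index lies over any given higher singularity.*

**PROOF:** For integers $a\ge b$ consider the one-parameter subgroup
$$\gamma(t):(\xi_0,\xi_1,y)\mapsto(t^{-b}\xi_0,\ t^{-a}\xi_1,\ t^{-a-b}y).$$
It multiplies $h_i$ by $t^{(i-1)a+(2-i)b}$ and $f_i$ by $t^{(i-2)a+(4-i)b}$. Suppose that $\gamma(t)F$ has a limit as $t\to0$. Then $\gamma(t)z$ has a limit $z'$, since $Y\to V$ is proper. As an invariant section is non-zero at $z$, the weight of $\gamma$ on the fibre of $L$ at $z'$ is non-negative.

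The weight on $\lambda$ is $a+b$. The weight $w_j$ on $\psi_j$ is $b$ if $x_j=0$ at $z$, and $a$ otherwise. Let $\Phi$ be the set of indices which are free at $z'$. The weight on $N_j$ is $w_j$ if $j\in\Phi$. It is zero otherwise, as one sees by applying (4) until the image of $z'_j$ lies on some $\Delta_i$ and then taking the residue. Hence
$$\sum_{j\in\Phi}w_j+\sum_j\epsilon_jw_j-\mu(a+b)\ge0. \tag{6}$$
Every index which is deep at $z$ is deep at $z'$, and so belongs to $\Phi$. Every index in $\Phi$ is free at $z$.

For (a) take $(a,b)=(1,1)$. The limit always exists, and (6) gives $|\Phi|\ge2\mu-\epsilon>3$.

For (b) assume $F=y^2$ and take $(a,b)=(-1,-1)$. Then $|\Phi|\le2\mu<4$.

For (c) assume $h_0=f_0=f_1=0$ and take $(a,b)=(1,0)$. The number of $j\in\Phi$ with $x_j\ne0$ is then at least $\mu-\epsilon>1$.

For (d) assume $h_0=h_1=f_0=\dots=f_3=0$ and take $(a,b)=(0,-1)$. The number of $j\in\Phi$ with $x_j=0$ is then at most $\mu<2$. $\Box$

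We now make a general choice of the parameters in (5). The diagonal torus $T\subset GL_2$ acts on $Y$, and only finitely many subtori occur as reduced identity components of stabilisers of geometric points. This follows by embedding $Y$ equivariantly in the product of $V$ and a projective space. Choose a non-trivial one-parameter subgroup in each of these subtori of positive dimension.

At a fixed point, the weight of one of these subgroups on $L$ is given by the left side of (6). This is a non-constant affine function of $(\mu,\epsilon_1,\dots,\epsilon_n)$, since either $a+b\ne0$ or every $w_j\ne0$. Only finitely many such functions occur, and we choose the parameters so that none of them vanishes.

**PROPOSITION 5.** *The stabiliser group scheme $H\subset G_k$ of every point $z\in Y^{ss}(k)$ is finite and diagonalisable.*

**PROOF:** Let $\nu(x)$ be the number of free indices $j$ with $x_j=x$. We claim that
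$$\sum_{x\in\mathbf P^1(k)}\min(2,\nu(x))\ge4. \tag{7}$$
If every $\nu(x)\le2$, this follows from Proposition 4(a). If some $\nu(x)\ge3$, then two free indices lie over the same point of $C_F$. That point is singular, and (7) follows from Proposition 4(c).

Let $R$ be a $k$-algebra, and let $\beta\in U(R)$ fix $z$. We show that $\beta=0$. Since $\beta$ fixes $F$, we have $2\beta=0$ and $\beta(\beta-h)=0$. So we may assume that $k$ has characteristic two. Since $\beta$ fixes each $c_j$, it vanishes at each $x_j$. Consider a point with $\nu(x)\ge2$, which we take to be $x=0$.

If $C_F$ has two points over $0$, then $h(0)\ne0$. So $\beta-h$ is a unit in $R[[x]]$, and $\beta=0$.

Otherwise there is a single point over $0$, which is singular, and we take it to be the origin. Let $i$ be the first index over it, and let $j>i$ be another free index over it. By (2) and (3), the line introduced at step $i$ has coordinate $s=(y+h)/x$. The substitution $y\mapsto y+\beta$ translates this line by $\beta'(0)$. It fixes the image of $z_j$ on the line, and this image has $s\ne\infty$ because $j$ is free. Hence $\beta'(0)=0$.

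Thus the cubic form $\beta$ vanishes to order at least $\min(2,\nu(x))$ at every $x$, and $\beta=0$ by (7). It follows that $H$ embeds in $GL_2$. By (7) it fixes two distinct points of $\mathbf P^1$, so it embeds in a torus and is diagonalisable.

If $H$ had positive dimension, it would contain a torus of positive dimension. After moving $z$ by $G(k)$ we could assume this torus to lie in $T$. One of the one-parameter subgroups chosen above would then fix $z$. It would act with weight zero on $L$ at $z$, because an invariant section is non-zero there. This contradicts the choice of parameters. $\Box$

## 3. Smooth Models

Proposition 4 does not bound the number of deep indices over a cusp. To describe the resulting singularities we use the tower $C^E_r\to Y^E_r$ of the Weierstrass family
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6$$
over $V^E=\mathbf A^5_{\mathbf Z}$. The cones which arise are closely related to the deformation spaces of elliptic $m$-fold points in [LP] and [St]. We derive the properties we need directly.

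In either tower, for a set $P$ of indices, let $Z_P$ be the closed set where all $j\in P$ are deep and the points $c_j$, $j\in P$, coincide.

Give $x$, $y$, $a_i$ the degrees $2$, $3$, $i$, and let $R_0$ be the coordinate ring of the affine Weierstrass family. Define an open subset $\operatorname{Spec}R_r\subset C^E_r$ by pulling the affine curve $\operatorname{Spec}R_{r-1}$ back to itself, stabilising along the diagonal, and deleting the new section.

By (4), the dualising sheaves of these affine curves are freely generated by $dx/(2y+a_1x+a_3)$, which has degree $-1$. So by (1) we can always choose $\varphi$ homogeneous of degree one. Each $R_r$ is then positively graded, with the new variable in (2) of degree one. Let $o_r\in Y^E_r(\mathbf Z)$ be the vertex of $\operatorname{Spec}R_{r-1}$, and let $o_0$ be the origin of $V^E$.

**LEMMA 6.** (a) *Over any $k$, the fibre of $C^E_r$ over $o_r$ has exactly one singular point. It is $o_{r+1}$, and it is not a node.*

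(b) *For $r\ge2$ we have $\operatorname{Spec}R_{r-1}\cong\mathbf A^3\times K_r$, where $K_r$ is the spectrum of a positively graded ring. The sets $Z_P$ are pulled back from $\mathbf G_m$-invariant subsets of $K_r$. The only points of $K_r$ at which all $r$ indices are deep are those of the vertex.*

(c) *For $r\le4$ the scheme $Y^E_r$ is smooth over $\mathbf Z$ along $o_r$. For $r\ge4$ the coordinate ring of $K_r$ is generated in degree one.*

**PROOF:** (a) Use induction on $r$. At the vertex of a fibre, $\varphi$ raises degrees and so is nilpotent on $I/I^2$. By Lemma 1 the only singular point on the new line is $s=0$. The group $\mathbf G_m$ acts non-trivially on the fibre of the dualising sheaf there. At a node it would act trivially, by taking residues.

(b) The three-dimensional group of substitutions $x\mapsto x+\alpha$, $y\mapsto y+\alpha'x+\alpha''$ acts on the tower and preserves the $Z_P$. We use $\alpha$ and $\alpha''$ to move the first point to the origin, so that $a_6=0$. By (3) the first stabilisation introduces $s=(y+a_1x+a_3)/x$. Eliminating $y$ gives the curve
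$$s\big((s-a_1)x-a_3\big)=x^2+a_2x+a_4. \tag{8}$$
The remaining parameter $\alpha'$ translates $s$. So there is a unique substitution after which the second point is $(x,s)=(e,0)$ for some $e$. This defines the slice $K_r$ and the product decomposition. On the slice $a_4=-e^2-a_2e$, so
$$K_2=\operatorname{Spec}\mathbf Z[a_1,a_2,a_3,e].$$

If the index 1 is deep, then $a_3=a_4=a_1^2+4a_2=0$, and (8) becomes $x(s^2-a_1s-a_2-x)=0$. If this curve is singular at $(e,0)$, then $e=a_2=0$, and hence $a_1=0$. This proves the last assertion for $r=2$, and the general case follows from (a).

(c) The cases $r\le2$ are now clear. Over $K_2$ the right side of (8) is $(x-e)(x+e+a_2)$. By (3) the second stabilisation introduces a variable $u$ with
$$us=x+e+a_2,\qquad u(x-e)=(s-a_1)x-a_3.$$
Eliminating $x$ gives
$$us(u-s+a_1)+b_1u+b_2s+b_3=0, \tag{9}$$
where $b_1=-2e-a_2$, $b_2=e+a_2$ and $b_3=a_3-a_1b_2$. The functions $a_1,b_1,b_2,b_3$ are again coordinates on $K_2$. Eliminating $b_3$ from (9) gives
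$$K_3=\operatorname{Spec}\mathbf Z[a_1,b_1,b_2,u_3,s_3],$$
where $(u_3,s_3)$ is the third point.

Over $K_3$ equation (9) takes the form
$$(u-u_3)(b_1+Q_1)+(s-s_3)(b_2+Q_2)=0,$$
where $Q_1$ and $Q_2$ are quadratic forms in $a_1,u_3,s_3,u,s$. The third stabilisation introduces a variable $v$ with
$$v(u-u_3)=b_2+Q_2,\qquad v(s-s_3)=-b_1-Q_1.$$
These equations eliminate $b_1$ and $b_2$. So $K_4=\operatorname{Spec}\mathbf Z[a_1,u_3,s_3,u,s,v]$, with all generators in degree one. Each later step takes a tensor product of such rings and adjoins a generator of degree one. $\Box$

For $P\subset\{1,\dots,n\}$ write $K_P$ for $K_{|P|}$, with its indices labelled by the elements of $P$ in order. Suppose that $P_1,\dots,P_m$ are disjoint. On $\prod K_{P_i}$ define $Z_P$ by pullback from the $i$th factor if $P\subset P_i$, and let it be empty if there is no such $i$.

Let $X$ be a scheme of finite type over $\mathbf Z$, with given closed subsets $Z_P$ for $|P|\ge5$. For $z\in X(\overline{\mathbf F}_p)$, let $\widehat{\mathcal O}_z$ be the completion of the strict henselisation at $z$. It is an algebra over the Witt ring $W=W(\overline{\mathbf F}_p)$.

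We call $X$ *conical* if the following holds at every such $z$. There are disjoint sets $P_1,\dots,P_m$ of size at least five, with $m\ge0$, such that $\widehat{\mathcal O}_z$ and the corresponding ring of $\prod K_{P_i}$ at its vertex become isomorphic over $W$ after adjoining power series variables, by an isomorphism matching the sets $Z_P$. If $X$ is conical and all the $Z_P$ are empty, then $m=0$ everywhere, so $X$ is smooth over $\mathbf Z$.

**PROPOSITION 7.** *The schemes $Y^{ss}$ and $K_P$ are conical. At each point the $P_i$ can be taken to be the sets of deep indices over the various cusps, omitting those with fewer than five elements.*

**PROOF:** By Lemma 6(b) we may replace $K_P$ by the Weierstrass tower, and treat the two towers together. Let $k=\overline{\mathbf F}_p$, let $z$ lie over the equation $F$, and let $\Gamma$ be the set of those points $c_j$ which are singular on $C_F$.

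We first show that the deformations at the points of $\Gamma$ are independent. For a cusp $c$ let $T_c=\widehat{\mathcal O}_{C_F,c}/(F_x,F_y)$, and for any other $c\in\Gamma$ let $T_c$ be the residue field. We claim that the map from the tangent space of the base,
$$(\dot h,\dot f)\longmapsto(\dot hy-\dot f)_c\in\bigoplus_{c\in\Gamma}T_c, \tag{10}$$
is surjective.

In the coordinates of §2 at a cusp, give $x$ and $y$ weights 2 and 3. The initial ideal of $(F,F_x,F_y)$ contains $y^2-f_3x^3$, $3x^2$ and $2y$. So in every characteristic $T_c$ is spanned by $1,x,x^2,y,xy$. It therefore suffices to prescribe two Taylor coefficients of $\dot h$ and three of $\dot f$ at each cusp, together with the value of $\dot f$ at each other point of $\Gamma$. Distinct singular points have distinct images in $\mathbf P^1$.

The Weierstrass curves have at most one singular point, so the claim holds for them. For the family of §2 there are three cases.

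* If $C_F$ is integral, it has at most two singular points.
* If $C_F$ is reduced and reducible, it has at most three singular points and no cusp.
* If $C_F$ is not reduced, it has no cusp, and $|\Gamma|\le3$ by Proposition 4(b).

In each case we impose at most four conditions on the cubic $\dot h$ and at most six on the sextic $\dot f$. This proves the claim.

Let $A_j$ be the ring $\widehat{\mathcal O}$ of $Y_j$ at $z_j$, and let $B_r$ be that of $Y_r^E$ at $o_r$. By (10), our family is a versal deformation of each cusp in $\Gamma$, as is the Weierstrass family at $o_0$. Two versal deformations of an isolated hypersurface singularity agree after adjoining variables. So, after adjoining variables to $A_0$, the surjectivity of (10) gives the case $j=0$ of the following statement, where $r(c)$ counts the deep indices $i\le j$ over the cusp $c$.

> The ring $A_j$ is a power series ring over the completed tensor product over $W$ of the $B_{r(c)}$. Its variables include, as distinct members, the parameters of all nodes over $\Gamma$ in the fibre of $C_j$, and the constant term of the local equation at each higher singularity in $\Gamma$ not among $c_1,\dots,c_j$. Over each cusp $c\in\Gamma$ this fibre has exactly one singular point which is not a node, and the formal germ of $C_j$ there is pulled back from that of $C^E_{r(c)}$ at $o_{r(c)+1}$.

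We prove it for all $j$ by induction. The ring $A_{j+1}$ is the complete local ring of $C_j$ at $z_{j+1}$, and there are four possibilities.

(i) The point $z_{j+1}$ is smooth in its fibre. Then we adjoin one variable. If the point lies on $\Sigma_j$, we take this variable to be the equation of $\Sigma_j$, and it is the parameter of the new node.

(ii) The point is a node with parameter $\tau$. Then $\tau$ is replaced by two variables with product $\tau$, and these are the parameters of the two new nodes.

(iii) The index $j+1$ is deep and lies over a cusp $c$. Then $B_{r(c)}$ is replaced by $B_{r(c)+1}$. By Lemma 6(a), stabilisation creates no node, and it has the required germ at the new singular point.

(iv) The index $j+1$ is deep and lies over a higher singularity. By Proposition 4(d) it is the first index over that point. So $A_{j+1}=A_j[[x,y]]/(F)$, where the constant term of $F$ is one of our variables. This variable is replaced by $x$ and $y$. In the coordinates of §2, formula (3) gives $\varphi(x)=y+h$ and $\varphi(y)=f/x$ on the closed fibre. Thus $\varphi$ is nilpotent on $I/I^2$, and the only singular point on the new line is $s=0$. Its equation $xs^2-hs-f/x=0$ has multiplicity three, so again no node is created.

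This completes the induction. By Lemma 6, the ring $B_r$ is a power series ring over $W$ if $r\le4$, and over the complete local ring of $K_r$ otherwise. An index which is not deep at $z$ is not deep nearby. For the deep indices over cusps, the conditions defining $Z_P$ depend only on the formal germs identified in (iii). Hence the sets $Z_P$ correspond as required. $\Box$

**LEMMA 8.** *There is a finite sequence of $G$-equivariant blow-ups $\widetilde Y\to Y^{ss}$, which is an isomorphism over the locus of smooth curves $C_F$, such that $\widetilde Y$ is smooth over $\mathbf Z$.*

**PROOF:** Let $X$ be conical, and choose $P$ maximal with $Z_P\ne\emptyset$. Blow up $Z_P$ with its reduced structure, and replace all the given closed sets by their strict transforms. Then $Z_P$ becomes empty. We claim that the blow-up is conical.

At a point of $Z_P$, maximality shows that $P$ is one of the $P_i$. By Lemma 6(b), the centre corresponds to the product of the vertex of $K_P$ and the other factors. This holds as schemes, because that product is reduced and reducedness is preserved by completion of excellent rings. Blow-ups and strict transforms commute with flat base change. So it suffices to consider the blow-up $\widetilde K_P$ of $K_P$ along its vertex.

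Let $K_P^*$ be the complement of the vertex. By Lemma 6(c), $\widetilde K_P$ is the total space of the tautological line bundle over $K_P^*/\mathbf G_m$. Thus there are smooth surjections
$$\widetilde K_P\longleftarrow K_P^*\times\mathbf A^1\longrightarrow K_P^*.$$
The strict transform of a $\mathbf G_m$-invariant closed set and its intersection with $K_P^*$ have the same inverse image in the middle term. By Proposition 7 and Lemma 6(b), $K_P^*$ is conical, with only proper subsets of $P$ occurring. The same is then true of $\widetilde K_P$, which proves the claim.

Start with $X=Y^{ss}$. Each step reduces the number of non-empty sets $Z_P$, so we reach a smooth scheme. The centres lie over singular curves $C_F$. They are invariant closed subschemes, since $G$ is smooth and preserves their underlying sets. $\Box$

The last step uses Bergh's destackification theorem [Be, Theorem 1.2], in the following form. Let $\mathcal X$ be an algebraic stack, smooth and of finite presentation over $\mathbf Z$, with finite inertia and diagonalisable stabilisers at geometric points. Then there is a finite sequence of blow-ups along smooth centres and root constructions along smooth divisors after which the coarse space is smooth over $\mathbf Z$. The stabilisers need not be reduced.

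**THEOREM 9.** *For every $n\ge4$ there is a smooth projective scheme $X_n$ over $\mathbf Z$, of relative dimension $n+3$, whose generic fibre is birational over $\mathbf Q$ to $M_{2,n}$.*

**PROOF:** The stack $[Y^{ss}/G]$ has affine diagonal, which is quasi-finite by Proposition 5. By Lemma 3 and the third fact preceding it, this stack has finite inertia and a projective coarse space. Its stabilisers are diagonalisable, so it is tame in the sense of [AOV].

Let $\kappa$ be the map from a tame stack of finite type over $\mathbf Z$ to its coarse space. The blow-up of an ideal $\mathcal I$ has coarse space $\operatorname{Proj}\bigoplus_d\kappa_*\mathcal I^d$, which is projective over the original coarse space. Its inertia is finite, and its stabilisers are subgroups of the original ones. A root construction does not change the coarse space.

By Lemma 8, the stack $[\widetilde Y/G]$ therefore satisfies the hypotheses of Bergh's theorem. Let $X_n$ be the coarse space of its destackification. Then $X_n$ is smooth and projective over $\mathbf Z$.

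Finally, $Y$ is integral and $Y^{ss}$ is not empty, by Lemma 2. Over $\mathbf Q$, the open subset of $Y$ where $C_F$ is smooth and the $c_j$ are distinct has quotient stack $\mathcal M_{2,n}$. Hence the generic fibre of $X_n$ is birational to $M_{2,n}$. $\Box$

## 4. Kodaira Dimension and Hodge Numbers

Barros and Mullane [BM] proved that, for $g\ge2$, the moduli space of $n$-pointed hyperelliptic curves of genus $g$ over $\mathbf C$ is of general type when $n\ge4g+7$. For $g=2$ this space is $M_{2,n}$. That such spaces are of general type for large $n$ goes back to the work of Caporaso, Harris and Mazur on fibre powers [CHM].

**COROLLARY 10.** *For every $d\ge18$ there is a smooth projective scheme over $\mathbf Z$ whose generic fibre is a geometrically irreducible variety of general type of dimension $d$.*

**PROOF:** Take $X_n$ with $n=d-3\ge15$, and use the birational invariance of the Kodaira dimension. $\Box$

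Let $S_w$ be the space of Siegel cusp forms of weight $w$ for $Sp_4(\mathbf Z)$. The classical relation between these forms and holomorphic forms on families of abelian surfaces gives the following.

**COROLLARY 11.** *For $m\ge2$ we have*
$$h^{2m+3,0}(X_{2m}(\mathbf C))\ge\dim S_{m+3}.$$
*In particular $h^{17,0}(X_n(\mathbf C))\ne0$ for every $n\ge14$.*

**PROOF:** Let $\phi\in S_{m+3}$. The expression
$$\phi(\tau)\,d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}\wedge\bigwedge_{i=1}^m\big(d\zeta_1^{(i)}\wedge d\zeta_2^{(i)}\big)$$
defines a holomorphic form of top degree on the $m$th fibre power of the universal principally polarised abelian surface. It is square integrable, since $\phi$ has finite Petersson norm. The map
$$(C;p_1,\dots,p_{2m})\longmapsto\big(\operatorname{Jac}C;\ (p_{2i-1}+p_{2i}-K_C)_{1\le i\le m}\big)$$
is dominant and generically finite. Pulling back thus gives a square integrable holomorphic form of top degree on a dense Zariski open subset of $X_{2m}(\mathbf C)$. Such a form extends holomorphically, and it is non-zero if $\phi$ is.

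For the last assertion take $m=7$ and Igusa's cusp form of weight 10 [Ig]. Then pull back along the dominant rational map $X_n\dashrightarrow X_{14}$ which forgets points. $\Box$

**Remark 12.** The variety $(X_n)_{\mathbf Q}$ is only birational to $\overline M_{2,n}$, and is not constructed as a resolution of it. We do not claim that its canonical bundle is ample. Nor do we know whether the dimension 18 in Corollary 10 can be lowered.
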